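# Bose-glass phases of ferromagnetic spin-1 bosons at finite hopping

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that the spin-1 Bose-Hubbard model with ferromagnetic interactions and diagonal disorder has a Bose glass (BG) phase at nonzero hopping, in every dimension and without a mean-field approximation. The scalar model is a special case. For a random potential and small hopping, correlations decay exponentially, the superfluid stiffness vanishes, and the compressibility is close to its atomic value. For smoothly distributed potentials, a BG layer separates the Mott insulator from any superfluid, at arbitrary hopping. For disorder in the scattering lengths alone, the atomic BG regions survive outside a small set of chemical potentials. The proofs use a resolvent inequality for the interacting Green function.

## 1 Introduction

Spin-1 atoms in a deep optical lattice are described by a Bose-Hubbard (BH) model with two scattering channels. Without disorder, its expected phases are the Mott insulator (MI) and the superfluid (SF). Fisher et al. [1] argued that disorder adds a third phase, the compressible but insulating BG, and that a direct MI–SF transition is then unlikely.

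Paganelli et al. [2] located the BG regions of the spin-1 model at zero hopping, for several kinds of diagonal disorder. Their finite-hopping results, like those of [3,4], are mean-field calculations. For scalar bosons there are detailed Monte Carlo phase diagrams, and the "theorem of inclusions" excludes a direct transition [5,6]. That argument assumes, on physical grounds, continuity and genericity of the critical surface.

Rigorous results cover MI phases at small hopping [7], large coordination number [8], and infinite-range hopping [9]. They also cover disordered hard-core bosons in one dimension, which map to free fermions [10,11]. We know of no earlier proof of a BG at nonzero short-range hopping, either for finite repulsion or in dimension $d\ge2$.

In this paper we give such a proof for ferromagnetic interactions. The main tool is an inequality of Simon–Lieb type [12], obtained by switching paths in a pair of dimer configurations, as in [13]. The closest work is [14], which uses dimer switching to prove Simon–Lieb inequalities for the quantum XY model. We have seen only part of it, and claim no priority for the dimer or hard-core inequality. The version proved here allows unbounded occupations and compares two different one-body Hamiltonians. We combine it with ideas from Anderson localization: Wegner estimates [15], multiscale analysis [16], fractional moments [17] and band-edge estimates [18,19].

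Sec. 2 introduces the model and proves the inequality. Sec. 3 derives a finite-size criterion for insulating behaviour. We apply it to disorder in the chemical potential in Sec. 4 (Theorems 1 and 2) and in the scattering lengths in Sec. 5 (Theorem 3). Sec. 6 concludes.

## 2 Model

Let $\mathbb T_L$ be the $d$-dimensional torus with $V=(2L+1)^d$ sites and sup-distance $|x-y|$. The Hamiltonian is

$$
\hat H=-t\sum_{\langle x,y\rangle,\sigma}(a^\dagger_{x\sigma}a_{y\sigma}+\text{h.c.})+\sum_x\Big[\frac{U_{0,x}}2n_x(n_x-1)+\frac{U_{2,x}}2(\mathbf S_x^2-2n_x)-(\mu+\epsilon_x)n_x\Big].
$$

We assume $U_{2,x}\le0$ and put $g_x=U_{0,x}+U_{2,x}$. The pairs $\omega_x=(\epsilon_x,g_x)$ are independent and identically distributed, with compact support $\Omega\subset\mathbb R\times(0,\infty)$. The point $(t,\mu)$ ranges over an arbitrary bounded open rectangle $(0,t_{\max})\times I$. Positive constants $c,C$ may depend on this rectangle, on $d$ and on the disorder law, but never on $L$.

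We first recall the reduction to scalar bosons [20,21]. The interaction at a site equals

$$\tfrac12g\,n(n-1)+\tfrac12|U_2|\,[n(n+1)-\mathbf S^2].$$

The second term is nonnegative and vanishes on fully polarized states. The rest of $\hat H$ acts only on particle positions. By Perron–Frobenius, its $N$-particle spatial ground state $\psi_N$ is unique, positive and symmetric. Every $N$-particle ground state of $\hat H$ is therefore $\psi_N$ times a spin vector. It suffices to study

$$
H=-\sum_{x,y}h_{xy}b_x^\dagger b_y+\sum_x\frac{g_x}2n_x(n_x-1), \tag{1}
$$

where $h_{xx}=\mu+\epsilon_x$ and $h_{xy}=t$ for neighbours. Ground-state energies and densities of the two models agree, and $|\langle a^\dagger_{x\sigma}a_{y\sigma'}\rangle|\le\langle b_x^\dagger b_y\rangle$.

For comparisons we allow any real $h$ with nonnegative off-diagonal entries. Define

$$
G_{xy}(\tau)=\frac{\operatorname{Tr}\,e^{-(\beta-\tau)H}b_xe^{-\tau H}b_y^\dagger}{\operatorname{Tr}e^{-\beta H}}\ge0\quad(0\le\tau<\beta),\qquad \chi^\beta_{xy}=\int_0^\beta G_{xy}(\tau)\,d\tau,
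$$

and extend $G$ periodically in $\tau$. We write $\chi$ and $\langle\cdot\rangle$ for the limits of $\chi^\beta$ and of the Gibbs state as $\beta\to\infty$.

For symmetric $h$, the particle number $N=\sum_x\langle n_x\rangle$ is a nondecreasing step function of $\mu$. The **charge gap** $\gamma$ is the distance from $\mu$ to its nearest jump. If $\gamma>0$, the ground state is unique, and every sector $N'\ne N$ lies at least $\gamma$ above the ground energy $E$. If $\gamma=0$, we set $\chi_{xy}=\infty$.

### 2.1 Atomic limit ($t=0$)

Away from its jumps, an isolated site has occupation and susceptibility

$$
n^{\rm at}=\#\{k\in\mathbb N_0:kg<\mu+\epsilon\},\qquad
\chi^{\rm at}=\frac{n^{\rm at}+1}{n^{\rm at}g-\mu-\epsilon}+\frac{n^{\rm at}}{\mu+\epsilon-(n^{\rm at}-1)g},
$$

where the last term is absent if $n^{\rm at}=0$. Let $\mathcal W$ be the set of $\mu$ for which $n^{\rm at}$ is not almost surely constant. Up to endpoints, these are the ferromagnetic BG regions of [2].

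### 2.2 Finite hopping ($t>0$)

**Lemma 1.** Let $h$ be symmetric. Every ground state has $\langle n_x^2\rangle\le C$. If $\gamma>0$, then

$$\|\chi\|\le C\gamma^{-2},\qquad 0\le\langle b_y^\dagger b_x\rangle\le C\chi_{xy}^{1/2}. \tag{2}$$

Here $C$ depends only on bounds for $g_x$, $1/g_x$ and $\sum_y|h_{xy}|$.

*Proof.* In a ground state,
$$0\le\langle b_x^\dagger[H,b_x]\rangle=\sum_yh_{xy}\langle b_x^\dagger b_y\rangle-g_x\langle n_x(n_x-1)\rangle .$$
Put $\nu=\max_x\langle n_x\rangle$. Then $\langle n_x^2\rangle\le C\nu$ for all $x$, so $\nu^2\le C\nu$. This proves the first claim.

For real $f$ and $b_f=\sum_xf_xb_x$, the double commutator gives
$$\langle b_f(H-E)b_f^\dagger\rangle+\langle b_f^\dagger(H-E)b_f\rangle=2\sum_xg_xf_x^2\langle n_x\rangle-f\cdot hf\le C\|f\|^2. \tag{3}$$
The spectral representation gives
$$\chi_{xy}=\int_0^\infty\big[\langle b_xe^{-\tau(H-E)}b_y^\dagger\rangle+\langle b_y^\dagger e^{-\tau(H-E)}b_x\rangle\big]d\tau .$$
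Thus $\chi$ is symmetric and positive semidefinite. In the sectors $N\pm1$ we have $(H-E)^{-1}\le\gamma^{-2}(H-E)$, which proves the norm bound. Both terms of the integrand are nonnegative, and their $\tau$-derivatives are bounded by (3) and Cauchy–Schwarz. Hence $\chi_{xy}\ge c\langle b_y^\dagger b_x\rangle^2$. ∎

From now on, absolute values and inequalities of matrices are entrywise. For a nonnegative square matrix $A$ with positive permanent, put
$$R^A_{ij}=\operatorname{per}A(j|i)/\operatorname{per}A,$$
where $A(j|i)$ omits row $j$ and column $i$.

**Lemma 2.** Any two such matrices of the same size satisfy $|R^A-R^B|\le R^B|A-B|R^A$.

*Proof.* Join each row to each column by three edges: a *common* edge of weight $\min(A,B)$, and two *private* edges of weights $(A-B)_+$ and $(B-A)_+$. An $A$-matching uses the first two kinds, and a $B$-matching uses the first and third.

The product $\operatorname{per}A(j|i)\operatorname{per}B$ is the total weight of pairs $(P,Q)$, where $P$ is an $A$-matching missing exactly row $j$ and column $i$, and $Q$ is a perfect $B$-matching. Their union contains an alternating path from column $i$ to row $j$.

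If all edges of this path are common, exchange them between $P$ and $Q$. This reversible operation bounds the weight of such pairs by $\operatorname{per}A\operatorname{per}B(j|i)$.

Otherwise let $e$ be the first private edge, joining row $k$ and column $l$. Delete $e$ and exchange the edges preceding it. Whichever matching contained $e$, the new $A$-matching misses row $j$ and column $l$, and the new $B$-matching misses row $k$ and column $i$. Given $e$, the operation is injective, because the exchanged segment is the component of column $i$ in the new union. These pairs therefore weigh at most
$$\sum_{k,l}\operatorname{per}B(k|i)\,|A-B|_{kl}\operatorname{per}A(j|l).$$
This proves $R^A-R^B\le R^B|A-B|R^A$. For the other sign, apply this bound to $(B^T,A^T)$ and transpose. ∎

**Proposition 3 (resolvent inequality).** Let $H,H'$ have the form (1), with the same $g_x$ and with matrices $h,h'$ that need not be symmetric. Then

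$$
|G'(\tau)-G(\tau)|\le\int_0^\beta G(\tau-\sigma)\,|h'-h|\,G'(\sigma)\,d\sigma . \tag{4}
$$

*Proof.* We represent the repulsion by exclusion among many auxiliary orbitals. Put $\delta=\beta/m$, $K=1+\delta h$ and $M_x=\lceil1/(\delta g_x)\rceil$. For large $m$, the entries of $K$ are nonnegative. Use indices $(x,k,\alpha)$ with $k\in\mathbb Z_m$ and $1\le\alpha\le M_x$. Define $A=1+W$, where the only nonzero entries of $W$ are
$$W_{(x,k+1,\alpha),(y,k,\alpha')}=K_{xy}/\sqrt{M_xM_y}.$$

Expand $\operatorname{per}A=\sum_S\operatorname{per}W_S$ over principal submatrices. In one time slice, summing over the choices of $S$ with occupations $n=(n_x)$ gives
$$\prod_x\binom{M_x}{n_x}M_x^{-n_x}=\frac{D(n)}{n!},\qquad D(n)=\prod_x\prod_{r=0}^{n_x-1}\Big(1-\frac r{M_x}\Big),\qquad n!=\prod_xn_x!.$$
The second quantization $\Gamma=\bigoplus_NK^{\otimes N}$ has matrix elements $\operatorname{per}K[n,n']/\sqrt{n!\,n'!}$, where rows and columns of $K$ are repeated according to the occupations. Therefore
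$$\operatorname{per}A=\operatorname{Tr}T^m,\qquad T=\Gamma D.$$

Let $u_{x,k}=M_x^{-1/2}\sum_\alpha e_{(x,k,\alpha)}$. In the expansion of $u_{x,j}\cdot R^Au_{y,0}$, one occupied orbital at $(y,0)$ has no incoming edge, and one at $(x,j)$ has no outgoing edge. The two orbitals may coincide. Choosing them gives factors $n_y$ and $n_x$. With the normalization above, this replaces $D$ in those slices by $Db_y^\dagger$ and $b_xD$, or by $b_xDb_y^\dagger$ if $j=0$. Thus, for $0\le j<m$,

$$
G^\delta_{xy}(j):=u_{x,j}\cdot R^Au_{y,0}=\frac{\operatorname{Tr}\,T^{m-1-j}\,\Gamma b_xD\,T^jb_y^\dagger}{\operatorname{Tr}T^m}. \tag{5}
$$

Construct $A'$ from $h'$ in the same way. The matrices $R^A$, $R^{A'}$ and $|A'-A|$ commute with time translations and with permutations of the orbitals at each $(x,k)$. They therefore preserve the fixed space of these permutations, which has orthonormal basis $u_{x,k}$. These vectors are nonnegative, so Lemma 2 gives
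$$|G'^{\delta}(j)-G^\delta(j)|\le\delta\sum_{k\in\mathbb Z_m}G^\delta(j-k-1)\,|h'-h|\,G'^{\delta}(k).$$

Finally let $m\to\infty$ on the fixed lattice. In each particle sector, $T=1-\delta H+O(\delta^2)$. In sector $N$ we also have $\|\Gamma\|\le e^{C'\delta N}$ and $\|D\|\le e^{-\delta(c'N^2-C'N)}$, with $c',C'$ independent of $\delta$ and $N$. Its contribution to either trace in (5) is thus bounded by a polynomial in $N$ times $e^{-c''N^2+C''N}$, uniformly in $j$ and large $m$. Hence $G^\delta(j)\to G(\tau)$ boundedly as $j\delta\to\tau$, and (4) follows by dominated convergence. ∎

Integrating (4) gives

$$|\chi'^{\beta}-\chi^\beta|\le\chi^\beta|h'-h|\chi'^{\beta}. \tag{6}$$

For symmetric $h'$, Cauchy–Schwarz and the convexity of $G'_{xx}$ in $\tau$ give $G'_{vy}\le1+\max_x\langle n_x\rangle'_\beta$. Taking $\tau=0$ in (4) and letting $\beta\to\infty$ therefore yields

$$|\langle n_x\rangle'-\langle n_x\rangle|\le C\min\Big(1,\sum_{u,v}\chi_{xu}|h'-h|_{uv}\Big). \tag{7}$$

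No gap is needed for the primed system in (7).

We can compare systems on different site sets by adding the missing sites as isolated ones. Indeed, $G$ vanishes between components and is computed separately within each.

**Lemma 4.** If $h$ is symmetric and the row sums of $\chi^\beta$ are at most $S$ for all large $\beta$, then $\gamma\ge1/S$.

*Proof.* For $|\mu'-\mu|\le a<1/S$, (6) bounds the row sums at $\mu'$ by $S/(1-aS)$. By (4) at $\tau=0$, the thermal particle number is then Lipschitz on this interval, uniformly in large $\beta$. Its limit has no jump there. ∎

Comparing with $t=0$ in (6), we obtain for every sample

$$\gamma\ge\frac1{\max_x\chi_x^{\rm at}}-2dt. \tag{8}$$

Without disorder, the right side is positive exactly inside the mean-field lobes of [1]. The true Mott lobes therefore contain the mean-field ones.

## 3 Diagonal disorder at finite hopping

For $1\le\ell<L$, close the cube of radius $\ell$ about $x$ into a torus, keeping its disorder. Call its susceptibility $\chi^{x,\ell}$, extended by zero outside the cube, and put
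$$Y_\ell(x)=\max_{|u-x|=\ell}\chi^{x,\ell}_{xu}.$$
Within the cube, only bonds at the boundary have changed. So (6) gives

$$\chi_{xy}\le\chi^{x,\ell}_{xy}+C\ell^d\,Y_\ell(x)\max_{|v-x|\le\ell+1}\chi_{vy}. \tag{9}$$

Isolating a single site instead gives

$$\chi_{xy}\le2dt\,\chi_x^{\rm at}\max_{|v-x|\le1}\chi_{vy}\qquad(x\ne y). \tag{10}$$

### 3.1 Insulating phases

Write $\zeta(r)=C\exp[-cr/\log(r+2)]$, with constants that may change from line to line. We call $(t,\mu)$ **insulating** if, for all $L,x,y$,

$$\mathbb P\big(\chi_{xy}>Ce^{-c|x-y|}\big)\le\zeta(|x-y|). \tag{11}$$

This property has three consequences.

*No condensate.* By Lemma 1, (11) also holds for $\langle b_x^\dagger b_y\rangle$, and $\mathbb E\langle b_x^\dagger b_y\rangle\le\zeta(|x-y|)$. The mean squared Hilbert–Schmidt norm of the one-body density matrix is then $O(V)$. No orbital is macroscopically occupied.

*No stiffness.* An imaginary twist multiplies the hopping across a cut by $e^{\pm\kappa}$. The free energy $F(\kappa)$ is analytic near zero, and the stiffness is proportional to $L^{2-d}F''(0)$. By gauge invariance, $F'(\kappa)$ is the current through the opposite cut, which vanishes at $\kappa=0$. Apply (4) at $\tau=0$ to this current, divide by $\kappa$, and let $\kappa\to0$ and then $\beta\to\infty$. This gives
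$$|F''(0)|\le CV^2\max_{|x-u|\ge L-1}\chi_{xu},$$
so the stiffness tends to zero in probability.

*Fast convergence of the density.* Put $\rho_L=\mathbb EN/V$ and $\rho=\limsup_L\rho_L$. By (7), for $L>\ell$,
$$|\rho_L-\rho_\ell|\le C\,\mathbb E\min(1,\ell^dY_\ell)\le\zeta(\ell).$$
In particular, suppose that $\mu_-<\mu<\mu_+$ and that both $(t,\mu_\pm)$ are insulating. Then

$$
\rho(\mu_-)=\rho(\mu_+)\ \Longrightarrow\ \mathbb P\big(\gamma<\min_\pm|\mu_\pm-\mu|\big)\le V[\rho_L(\mu_+)-\rho_L(\mu_-)]\to0. \tag{12}
$$

We call an insulating point a **Bose glass** if $\rho(\mu-\eta)<\rho(\mu+\eta)$ for every $\eta>0$. Theorem 1 will also give a positive, finite derivative.

### 3.2 A finite-size criterion

Write $[X]_s=(\mathbb EX^s)^{1/s}$ and
$$w(t,\mu)=\sup_{L\ge0}V^{-3}\,\mathbb E\gamma^{-1/2},$$
where $L=0$ means an isolated site. By (2),

$$[\,\|\chi\|\,]_{1/4}\le Cw^4V^{12}. \tag{13}$$

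**Lemma 5.** (a) For any disorder law, $\int_Iw\,d\mu\le C$.

(b) If $\epsilon_x$ is independent of $g_x$ and has a density $p$ of bounded variation, then $w\le C$.

*Proof.* By Lemma 1, $N\le CV$ on bounded intervals of $\mu$. Hence at most $CV$ jumps $\mu_j$ lie within distance one of $I$. Since $\gamma^{-1/2}\le1+\sum_j|\mu-\mu_j|^{-1/2}$, we have $\int_I\gamma^{-1/2}d\mu\le CV$. Multiplying by $V^{-3}$ and summing over $L$ proves (a).

For (b), shifting all $\epsilon_x$ by $2\eta$ changes their joint density by at most $CV\eta$ in $L^1$. So for $\eta\le1$,
$$\mathbb P(\gamma<\eta)\le\mathbb E[N(\mu+\eta)-N(\mu-\eta)]\le CV^2\eta .$$
This gives $\mathbb E\gamma^{-1/2}\le CV$. ∎

**Proposition 6.** There is a constant $q$ with the following property. Suppose that, for some $K\ge2$ and $\ell\ge1$,

$$w(t,\mu)\le K,\qquad[Y_\ell]_{1/8}\le(K\ell)^{-q}. \tag{14}$$

Then $(t,\mu)$ is insulating. Moreover the variables $\chi_{xy}$ are tight, meaning that $\sup_{L,x,y}\mathbb P(\chi_{xy}>\lambda)\to0$ as $\lambda\to\infty$. For fixed $K$ and $\ell$, both conclusions are uniform in $(t,\mu)$.

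*Proof.* Put
$$L_0=\ell,\qquad L_{k+1}=2L_k+2,\qquad s_k=\frac1{8+4k},\qquad z_k=[Y_{L_k}]_{s_k},$$
and let $V_k$ be the corresponding volumes. On $\mathbb T_{L_{k+1}}$ take $|y|=L_{k+1}$. Applying (9) first at $0$ and then at $y$ gives
$$\chi_{0y}\le CL_k^{2d}\,Y_{L_k}(0)\,Y_{L_k}(y)\,\|\chi\|.$$
The two cubes are disjoint, so the two factors $Y$ are independent. Apply Hölder's inequality with $1/s_{k+1}=1/s_k+4$, together with (13). Maximizing over $y$ costs a factor $V_{k+1}^{1/s_{k+1}}$. Hence
$$z_{k+1}\le CK^4V_{k+1}^{26+4k}z_k^2\le(K\ell)^{q_1(k+1)^2}z_k^2,$$
with $q_1$ independent of $k,K,\ell$. Since $\sum_{n\ge1}n^22^{-n}=6$,
$$2^{-k}\log z_k\le\log z_0+6q_1\log(K\ell).$$
The choice $q=6q_1+1$ gives $z_k\le2^{-2^k}$.

Now allow constants to depend on $K$ and $\ell$. Tori with $L\le\ell$ are covered by (13). For $L>\ell$, choose $J$ with $L_J<L\le L_{J+1}$. Put $\chi^{(k)}=\chi^{x,L_k}$ for $k\le J$, and $\chi^{(J+1)}=\chi$. By (9),
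$$\chi^{(k+1)}_{xy}\le\chi^{(k)}_{xy}+X_k,\qquad X_k=CL_k^d\,Y_{L_k}(x)\,\|\chi^{(k+1)}\|.$$
Hölder's inequality gives $[X_k]_{s_{k+1}}\le Ce^{-2c2^k}$. Therefore

$$\mathbb P(X_k>\lambda e^{-c2^k})\le C\lambda^{-s_{k+1}}e^{-c2^ks_{k+1}}. \tag{15}$$

If $L_j<|x-y|\le L_{j+1}$, then $\chi^{(j)}_{xy}=0$, so $\chi_{xy}\le\sum_{k=j}^JX_k$. Summing (15) with $\lambda=1$ proves (11).

For all $x,y$ we have $\chi_{xy}\le\|\chi^{(0)}\|+\sum_kX_k$. The sum of the right sides of (15) tends to zero as $\lambda\to\infty$. Together with (13), this proves tightness. ∎

At small hopping the criterion holds with $\ell=1$. Indeed, if $w\le K$, then (10) and (13) give $[Y_1]_{1/8}\le CK^8t$. Thus

$$w(t,\mu)\le K\ \text{ and }\ t<t_0(K)\quad\Longrightarrow\quad(t,\mu)\text{ is insulating}. \tag{16}$$

Uniformly over these points and over $L$, as $t\to0$,

$$\sum_{x\ne0}\mathbb E\min(1,\chi_{0x})\to0,\qquad\sum_x\mathbb E\min\big(1,t\max_{|u|\le1}\chi_{xu}\big)\to0. \tag{17}$$

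Each term tends to zero by tightness, using (10) and (13) for the first sum. The bound (11) provides a summable majorant.

## 4 Disorder in the chemical potential

We begin with small hopping.

**Theorem 1.** Let $\epsilon_x$ be independent of $g_x$, with a density $p$ of bounded variation. There is $t_0>0$ such that, for $0<t<t_0$, every $\mu\in I$ is insulating and $\rho$ is Lipschitz on $I$.

Let $I'\subset I$ be a compact interval. Suppose that for each $\mu\in I'$, almost surely, $p$ is continuous at all the points $kg_0-\mu$, $k\in\mathbb N_0$. Then, uniformly for almost every $\mu\in I'$,

$$\frac{\partial\rho}{\partial\mu}=\sum_{k\ge0}\mathbb E\,p(kg_0-\mu)+o(1)\qquad(t\to0). \tag{18}$$

For example, take constant $g$ and $\epsilon_x$ uniform on $[-\Delta,\Delta]$, with $\Delta<g/2$. Every compact part of an atomic window $|\mu-kg|<\Delta$ is then a BG at small $t$, with compressibility $1/(2\Delta)+o(1)$.

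*Proof.* Lemma 5(b) and (16) give the insulating property.

Let a superscript $e$ denote the sample with $\epsilon_0$ replaced by $e$. Differentiate the product density, and use translation invariance and $\int dp=0$. This gives, in the sense of distributions,
$$\rho_L'(\mu)=-\int\mathbb E[N^e-N]\,dp(e).$$
By (7), $|\langle n_x\rangle^e-\langle n_x\rangle|\le C\min(1,\chi_{x0})$, where $\chi$ belongs to the original sample. So $|\rho_L'|\le C$ by (11), and $\rho$ is Lipschitz. By (17), the sites $x\ne0$ contribute $o(1)$, leaving
$$\rho_L'(\mu)=-\int\mathbb E\langle n_0\rangle^e\,dp(e)+o(1).$$

As a trial state, take the atomic ground state at site $0$ times the reduced ground state of the other sites. The hopping energy changes by at most $Ct$. Hence the mean on-site energy at $0$ exceeds its minimum by at most $Ct$. This energy is convex in $n$, so
$$|\langle n_0\rangle^e-n_0^{{\rm at},e}|\le C\min\Big(1,\frac t{\operatorname{dist}(\mu+e,\,g_0\mathbb N_0)}\Big).$$
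Average the right side over $g_0$ and integrate it against $|dp|$. The result is continuous in $\mu$ and, by hypothesis, decreases to zero on $I'$ as $t\downarrow0$. Dini's theorem makes the convergence uniform.

Finally, $-\int\mathbb E\,n_0^{{\rm at},e}\,dp(e)=\sum_k\mathbb E\,p(kg_0-\mu)$. All errors are uniform in $L$. Integrating over subintervals and letting $L\to\infty$ proves (18). ∎

We now allow arbitrary hopping. Define the MI region $\mathcal M$ as the set of points of the rectangle where $\gamma$ does not tend to zero in probability as $L\to\infty$. It contains the regions given by (8). Step 2 below shows that on $\mathcal M$ every large sample has a gap bounded away from zero, so $\rho$ is locally constant in $\mu$.

**Theorem 2.** Let $g$ be constant, and let $\epsilon_x$ have a density in $C^\infty(\mathbb R)$ with support $[-\Delta,\Delta]$. There is $r>0$ such that every point of the rectangle at distance less than $r$ from $\mathcal M$ is insulating. Those outside $\mathcal M$ are Bose glasses.

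Thus every path from a Mott lobe to a superfluid crosses a BG layer. This includes paths through the tip of the lobe, and it holds however small $\Delta>0$ is.

*Proof. Step 1: a gap implies decay.* Suppose $\gamma\ge\eta$, with $\eta\le1$. Following [18], put $h'=e^\phi he^{-\phi}$ with $\phi_x=\kappa|x-y|$ and $0<\kappa\le1$. Conjugation by $e^{\sum_x\phi_xn_x}$ shows that $\chi'=e^\phi\chi e^{-\phi}$. By (6),
$$\|\chi'\|\le\|\chi\|+C\kappa\|\chi\|\|\chi'\|.$$
Taking $\kappa=c\eta^2$ and using (2), we obtain

$$\chi_{xy}\le C\eta^{-2}e^{-c\eta^2|x-y|}. \tag{19}$$

*Step 2: on $\mathcal M$, every large sample is gapped.* Fix a point of $\mathcal M$. For some $\eta_0\in(0,1)$ and infinitely many sizes, $\mathbb P(\gamma\ge\eta_0)\ge\eta_0$.

Fix an integer $R$ and $\delta>0$. With probability tending to one, a large torus contains every pattern of potentials in $[-\Delta,\Delta]$ on a cube of radius $R$, to accuracy $\delta$. This follows by testing a finite net of patterns on disjoint cubes. So some sample $h^*$ contains all these patterns and has $\gamma\ge\eta_0$. By (19), the row sums of $\chi^*$ are smaller than a constant $S_0$ that does not depend on $R$ or $\delta$.

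Take any sample $h$ on $\mathbb T_L$ with $L>R$, and any site $x$. Identify the cube about $x$ with a matching cube of $h^*$. The sum $\sum_v|h-h^*|_{uv}$ is at most $\delta$ for $|u-x|<R$, and at most $C$ elsewhere. By (19), we can choose $R$ and $\delta$ in terms of $\eta_0$ so that
$$\sum_{u,v}\chi^*_{xu}|h-h^*|_{uv}<\tfrac12.$$
For large $\beta$, (6) now shows that the largest row sum $S$ of $\chi^\beta$ satisfies $S\le S_0+S/2$. Lemma 4 gives $\gamma\ge1/(2S_0)$.

*Step 3: an estimate uniform on $\mathcal M$.* Suppose that $L>R$ and all $|\epsilon_x|\le\Delta-\eta$. Every uniform shift of the potential by at most $\eta$ is still an admissible sample, and so has no level crossing. Hence $\gamma\ge\eta$. This bound no longer involves $\eta_0$.

Take $\ell$ large and $\eta=\ell^{-1/3}$. Let $\mathcal A$ be the event that all $|\epsilon_x|\le\Delta-\eta$ on $\mathbb T_\ell$. The density vanishes to infinite order at $\pm\Delta$, so $\mathbb P(\mathcal A^c)$ decreases faster than any power of $\ell$.

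On $\mathcal A$, extend the potential by zeros to a torus with $L>\max(R,\ell)$. That torus satisfies (19). Use it as the unprimed system in (6), and $\mathbb T_\ell$ as the primed one. Off $\mathcal A$, use $Y_\ell\le\|\chi^{0,\ell}\|$. Together these give
$$Y_\ell\le\big(C\ell^{d+1}e^{-c\ell^{1/3}}+\mathbf 1_{\mathcal A^c}\big)\big(1+\|\chi^{0,\ell}\|\big).$$
By Lemma 5(b), $w\le K$ on the whole rectangle, for some $K\ge2$. Hölder's inequality and (13) show that $[Y_\ell]_{1/8}$ decreases faster than any power of $\ell$, uniformly on $\mathcal M$. Fix $\ell$ so that $\mathbb EY_\ell^{1/8}\le\frac12(K\ell)^{-q/8}$ throughout $\mathcal M$.

*Step 4: leaving $\mathcal M$.* By (6), moving $(t,\mu)$ a distance less than $r$ changes $Y_\ell$ by at most $Cr\|\chi\|\|\chi'\|$, where both matrices refer to $\mathbb T_\ell$. By (13), $\mathbb EY_\ell^{1/8}$ increases by at most $C(\ell)r^{1/8}$. For small $r$, (14) still holds, so the new point is insulating.

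If the new point lies outside $\mathcal M$, then $\gamma\to0$ in probability. Nearby chemical potentials are also insulating. So (12) forces $\rho(\mu-\eta)<\rho(\mu+\eta)$ for every $\eta>0$. ∎

## 5 Disorder in the scattering lengths

The couplings $U_0$ and $U_2$ are proportional to $a_0+2a_2$ and $a_2-a_0$, with the same constant. Thus $g$ depends only on $a_2$. By the reduction in Sec. 2, disorder in $a_0$ leaves the spatial ground state unchanged at every hopping, provided $U_{2,x}\le0$ everywhere. The absence of a BG induced by $a_0$, found at $t=0$ in [2], is in this sense exact. This observation needs only the argument of [20,21].

Disorder in $a_2$, $U_0$ or $U_2$ makes $g_x$ random. The next theorem covers these three cases and does not require a random potential.

**Theorem 3.** Let $\Omega$ be connected. For every $\theta>0$ there is $t_0>0$ with the following property. For each $0<t<t_0$, outside a set of chemical potentials of Lebesgue measure less than $\theta$, every $\mu\in I$ is insulating and every $\mu\in\mathcal W\cap I$ is a Bose glass.

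*Proof.* By Lemma 5(a), choose $K\ge2$ so that $\mathcal G_t=\{\mu\in I:w(t,\mu)\le K\}$ misses measure less than $\theta/2$, for every $t$. By (16), its points are insulating when $t$ is small.

Let $\pi(\mu)$ be the probability that two independent copies of $n^{\rm at}$ differ. Choose $\pi_0>0$ so that $\{\mu\in\mathcal W\cap I:\pi(\mu)<\pi_0\}$ has measure less than $\theta/2$. Fix $\mu\in\mathcal G_t$ with $\pi(\mu)\ge\pi_0$.

Let $N^\circ$ be the particle number of the system with site $0$ removed. It does not depend on $\omega_0$. Cutting the bonds at $0$ and using (7) and (17), we obtain
$$\mathbb E|N-N^\circ-n_0^{\rm at}|=o(1)\qquad(t\to0),$$
uniformly in $L$ and $\mu\in\mathcal G_t$. For small $t$, resampling $\omega_0$ therefore changes $N$ with probability at least $\pi_0/2$.

Hence, with probability at least $\pi_0/2$ over the other sites, $N$ is a nonconstant function of $\omega_0\in\Omega$. Since $\Omega$ is connected, two particle sectors then share the ground energy at some $\omega^*\in\Omega$.

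Use the ground states at $\omega^*$ and at $\omega_0$ as trial states for each other. The moment bound of Lemma 1 shows that, at $\omega_0$, both sectors lie within $C|\omega_0-\omega^*|$ of the ground energy. Thus $\gamma\le C|\omega_0-\omega^*|$. By compactness, balls of a fixed radius centred in $\Omega$ have probability bounded below. Consequently
$$\inf_L\mathbb P(\gamma<\eta)>0\qquad\text{for every }\eta>0.$$

All but countably many points of $\mathcal G_t$ are limits of points of $\mathcal G_t$ from both sides. At any such $\mu$ with $\pi(\mu)\ge\pi_0$, (12) gives $\rho(\mu_-)<\rho(\mu_+)$ for pairs $\mu_-<\mu<\mu_+$ arbitrarily close to $\mu$. Since $\rho$ is nondecreasing, $(t,\mu)$ is a Bose glass. ∎

## 6 Conclusions

We have shown that the ferromagnetic BG regions found in the atomic limit in [2] persist in the full quantum model, in every dimension. For a random potential we obtained the compressibility to leading order at small hopping. For smoothly distributed potentials we proved that a BG separates the Mott lobes from any superfluid, as anticipated in [1] and argued in [5]. The resolvent inequality makes the charge gap the only spectral quantity that has to be estimated, so no control of neutral excitations is needed.

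Several questions remain open:

- Theorem 2 does not cover the uniform distribution, although Theorem 1 does.
- Theorem 3 leaves an exceptional set of chemical potentials.
- Theorems 2 and 3 show that the density increases, but give no lower bound on its derivative.
- We do not prove that a superfluid exists.
- For $U_2>0$ the scalar reduction fails, so the antiferromagnetic phases of [2,3], including the BG of singlets, are not covered.
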